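\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
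\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Wb}{\overline W}
\title[The cone theorem in mixed characteristic]
{The cone theorem for $+$-regular pairs\\ in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $(X,\Delta)$ be a $+$-regular pair, projective over a complete
local domain of mixed characteristic with algebraically closed residue
field. We prove the cone theorem for $(X,\Delta)$ in every dimension
and every residue characteristic. The negative extremal rays are
spanned by rational curves of length at most $d+1$, where $d$ is the
dimension of the closed fiber. We also show that a regular proper
algebraic space over such a base is projective unless it contains a
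rational curve whose negative lies in the closed cone of curves.
Both results follow from a subadjunction theorem for subvarieties of
the closed fiber. Vanishing on the absolute integral closure gives a
twisted splitting. Multiplying it by roots of sections moves it onto
the subvariety, where it becomes a Frobenius trace. Neither resolution
of singularities nor the minimal model program is used.
\end{abstract}
\maketitle

\section{Introduction}

Mori's cone theorem describes the part of the cone of curves on which
the canonical class is negative. That part is locally polyhedral, and
its edges are spanned by rational curves. In characteristic zero,
vanishing theorems extend this description to singular pairs. Does it
hold for pairs of arbitrary dimension in mixed characteristic?

\citet[Theorem~9.28]{BMPSTWW} prove it for $\QQ$-factorial dlt
threefolds of residue characteristic greater than five.
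\citet{Waldron} treats fourfolds with effective log canonical class,
with the same restriction on the characteristic and assuming log
resolutions. We prove it in all dimensions and residue characteristics
for $+$-regular pairs. These are the mixed characteristic analogue of
strongly $F$-regular pairs, and form a smaller class than klt pairs.
The main step also applies to proper algebraic spaces. It extends to
mixed characteristic the projectivity criterion of \citet{VP}.

\subsection{Conventions and the main results}
We fix a complete Noetherian local domain $(\Lambda,\fm)$ of
characteristic zero, whose residue field $k$ is algebraically closed
of characteristic $p>0$. A \emph{$\Lambda$-space} is a normal integral
algebraic space $X$, proper and surjective over $\Spec\Lambda$. We
write $n$ for its absolute dimension and $X_0$ for its reduced closed
fiber. A \emph{subvariety} of $X_0$ is an integral closed subspace.
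Curves are one-dimensional subvarieties of $X_0$, and a curve is
\emph{rational} if its normalization is $\PP^1_k$. Nefness, ampleness
and projectivity are relative to $\Lambda$. The closed cone spanned by
the numerical classes of curves is $\NE(X)$. For a closed subset
$Z\subset X_0$, the curves in $Z$ span a closed subcone $\NE_Z(X)$.
An $\RR$-Cartier divisor is \emph{big on} a subvariety if its pullback
to a normal projective birational model of that subvariety is big.

A \emph{pair} $(X,\Delta)$ consists of a $\Lambda$-space and an
effective $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. Let
$X^+$ be the normalization of $X$ in an algebraic closure of its
function field. The pair is \emph{$+$-regular} at a closed point $x$ if
\begin{equation}\label{eq:regular}
 H^n_x\bigl(X,\cO_X(K_X)\bigr)\longrightarrow
 H^n_x\bigl(X,\cO_{X^+}(K_X+\Delta)\bigr)
\end{equation}
is injective. This holds when the completed local pair is globally
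$+$-regular in the sense of \citet{BMPSTWW}, and in particular when it
is BCM-regular in the sense of \citet{MaSchwede}. We call $(X,\Delta)$
\emph{stably $+$-regular} if, for every effective $\QQ$-Cartier divisor
$G$, there is a rational $\varepsilon>0$ such that
$(X,\Delta+\varepsilon G)$ is $+$-regular at all closed points. If $X$
is regular, then $(X,0)$ is stably $+$-regular, whatever the
singularities of the closed fiber (Lemma~\ref{lem:regular}).

\begin{theorem}\label{thm:cone}
Let $(X,\Delta)$ be a pair with $X$ projective, and put $d=\dim X_0$.
Let $Z\subset X_0$ be a closed subset such that $(X,\Delta)$ is
$+$-regular at all closed points outside $Z$. For every ample
$\RR$-divisor $H$ there are finitely many rational curves
$C_1,\ldots,C_r$ such that:
\begin{enumerate}
\item $0<-(K_X+\Delta)\cdot C_i\le d+1$ for all $i$.
\item $\NE(X)=\NE(X)_{K_X+\Delta+H\ge0}+\NE_Z(X)
       +\sum_i\RR_{\ge0}[C_i]$.
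\end{enumerate}
\end{theorem}

If $Z$ is empty or finite, this is the cone theorem in its usual form.
The $(K_X+\Delta)$-negative extremal rays are then spanned by rational
curves, and do not accumulate in the negative half-space. It follows
that the nef threshold of $K_X+\Delta$ with respect to an ample
$\QQ$-divisor is rational. The bound $d+1$ is attained by
$\PP^d_\Lambda$. We do not assume that $X$ is $\QQ$-factorial.

\begin{theorem}\label{thm:proj}
Let $X$ be a $\QQ$-factorial $\Lambda$-space that carries a stably
$+$-regular pair; for example, let $X$ be regular. The following are
equivalent:
\begin{enumerate}
\item $X$ is a projective scheme over $\Lambda$.
\item No rational curve $C$ satisfies $-[C]\in\NE(X)$.
\item Some nef $\RR$-Cartier divisor has positive degree on every
rational curve.
\end{enumerate}
Moreover, a Cartier divisor on $X$ is ample if and only if it is
positive on every curve and on $\NE(X)\setminus\{0\}$.
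\end{theorem}

In particular, such a space is projective if its closed fiber contains
no rational curve. Corollary~\ref{cor:integers} gives a version over
the integers.

\subsection{Background and known results}
For smooth varieties the cone theorem is due to \citet{Mori}, and
\citet[Chapter~3]{KM} give an account of the singular case in
characteristic zero. In mixed characteristic, surfaces were treated by
\citet{Tanaka}, and threefolds by \citet{BMPSTWW} and \citet{TY}.
\citet{HW} obtain relative and semistable cases of the minimal model
program for fourfolds, assuming resolutions. The proofs of the cone
theorem in dimensions three and four use adjunction to divisors,
where the theorem is already known. We instead restrict in one step to
a subvariety of arbitrary codimension.

In characteristic zero, \citet{VP} proves the analogue of
Theorem~\ref{thm:proj} for $\QQ$-factorial klt spaces. His result
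refines work of Peternell, Shokurov and Koll\'ar on nonprojective
Moishezon spaces. The proof runs a minimal model program, and he notes
that it extends to mixed characteristic in dimension three.
\citet{KollarSeshadri} points out that Kleiman's criterion is not known
for algebraic spaces in general.

Several ideas in our proof come from earlier work. In characteristic
zero, the subadjunction theorem of \citet{Kawamata} is used to find
rational curves in base loci by \citet{Takayama}, and a variant is used
in null loci by \citet{CaoHoring}. Its Frobenius counterpart is the
$F$-adjunction of \citet{Schwede}. \citet{CTX} adapt the cutting
method of \citet{AngehrnSiu} to characteristic $p$ by taking a separate
threshold for each power of Frobenius, and prove that strictly nef
adjoint divisors on strongly $F$-regular pairs are ample. We also take
a separate threshold for each power. However, our sections live only
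on subvarieties, and we stop cutting at a prescribed subvariety rather
than at a point. Proposition~\ref{prop:splitting} is a variant of the
global generation results of \citet{BMPSTWW} and \citet{HLS}. The
essential input is the vanishing theorem of \citet{Bhatt}.

The proof has three stages. Section~\ref{sec:splitting} constructs a
map onto the structure sheaf, near a given point, from a twist of the
structure sheaf of the absolute integral closure. It also shows that
sheaves of this kind are generated modulo $p$ after a uniform twist.
In Section~\ref{sec:subadjunction}, we reduce the map modulo a
subvariety $W\subset X_0$ and multiply it by roots of sections until it
factors through Frobenius on $W$. Duality then bounds the canonical
class of $W$. In Section~\ref{sec:curves}, we take $W$ maximal among the
subvarieties on which an adjoint divisor is not big. Maximality
supplies the required sections, and the bound allows us to apply
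bend-and-break on $W$.

\section{Splittings from the absolute integral closure}\label{sec:splitting}

Let $X$ be a $\Lambda$-space. By Chow's lemma
\citep[Theorem~IV.3.1]{Knutson}, there is a birational morphism
$\pi:Y\to X$ from a normal projective $\Lambda$-scheme. Fix such a
morphism, an effective ample $\QQ$-divisor $A$ on $Y$, and a very
ample Cartier multiple $L$ of $A$. We take $K_X=\pi_*K_Y$, and identify
$\QQ$-Cartier divisors on $X$ with their pullbacks to $Y$. The letter
$q$ always denotes a power of $p$.

\subsection{Roots and vanishing}
For a $\QQ$-Cartier divisor $M$ on $Y$, let $\cB(M)$ be the direct
image on $X$ of the invertible sheaf $\cO_{Y^+}(M)$. It is
quasi-coherent, and there are products
$\cB(M)\otimes\cB(M')\to\cB(M+M')$. If $M$ comes from $X$, then $\cB(M)$
is the direct image of $\cO_{X^+}(M)$. We write $\cB$ when the divisor
is determined by the context.

A \emph{chart} is a connected affine scheme $U$, \'etale over $X$. The
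scheme $Y^+\times_XU$ is a finite disjoint union of copies of
$(Y\times_XU)^+$. It is normal, and its function fields are
algebraically closed. Hence every section of $\cB(qM)$ over $U$ is the
$q$-th power of a section of $\cB(M)$. We also have
$(y\pm z)^q\equiv y^q\pm z^q$ modulo $p\cB$.

\begin{lemma}\label{lem:roots}
Let $y\in\cB(M)(U)$ and $x_1,\ldots,x_t\in\cO(U)$. If
$y^q\in(p,x_1,\ldots,x_t)\cB(qM)$, then
$y\in(p^{1/q},x_1^{1/q},\ldots,x_t^{1/q})\cB(M)$ for any choice of the
roots.
\end{lemma}
\begin{proof}
Write $y^q\equiv\sum x_ic_i$ modulo $p$, and put
$z=y-\sum x_i^{1/q}c_i^{1/q}$. Then $z^q\in p\cB(qM)$. By normality,
$z/p^{1/q}$ is a section of $\cB(M)$.
\end{proof}

We use two vanishing theorems. In both, $T$ is an excellent local
$\ZZ_p$-algebra of residue characteristic $p$, and $V$ is a normal
integral projective $T$-scheme on which $p\ne0$. Let $V_0$ be its
closed fiber and $M$ a $\QQ$-Cartier divisor on $V$.
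\begin{enumerate}
\item[(V1)] If $M$ is zero or ample, then $p$ acts invertibly on
$H^i(V^+,\cO(M))$ for $i>0$.
\item[(V2)] If $M$ is ample, then $H^i_{V_0}(V^+,\cO(-M))=0$ for
$i<\dim V$.
\end{enumerate}
Since $M$ becomes Cartier on a finite cover, these are statements about
line bundles. Statement (V2) is \citet[Corollary~3.7]{BMPSTWW}. For
$M=0$, statement (V1) follows from \citet[Theorem~1.11]{Bhatt}. For
ample $M$, it says that finite covers annihilate the higher cohomology
of $M$ modulo $p$ and the $p$-torsion in the cohomology of $M$. Over
$\ZZ_p$, these assertions are \citet[Theorem~1.3(3)]{Bhatt} and
\citet[Theorem~4.7]{BhattICM}. Every class in question is pulled back
from that case. Indeed, descend $V$, $M$ and the class to a finitely
generated $\ZZ_p$-subalgebra of $T$, compactify its spectrum, and twist
$M$ by a large multiple of the divisor at infinity.

The following consequence of Bhatt's theorem is well known.

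\begin{lemma}\label{lem:regular}
Suppose that $X$ is regular. If an effective Cartier divisor $G$ has
order less than $m$ at a closed point $x$, then $(X,G/m)$ is
$+$-regular at $x$. Consequently $(X,0)$ is stably $+$-regular.
\end{lemma}
\begin{proof}
Let $(R,\fm_R)$ be the local ring of a chart at a point over $x$, and
let $f\in R$ define $G$. The $p$-adic completion $B$ of $R^+$ is
Cohen--Macaulay \citep{Bhatt,BMPSTWW}, and so is faithfully flat over
$R$. If $f^{1/m}\in\fm_RB$, then $f\in\fm_R^mB\cap R=\fm_R^m$, contrary
to the hypothesis. By flatness, $B/\fm_RB$ embeds in
$H^n_{\fm_R}(R)\otimes B=H^n_{\fm_R}(R^+)$. Thus $f^{1/m}$ does not
annihilate the image of the socle of $H^n_{\fm_R}(R)$, and
\eqref{eq:regular} is injective. Finally, the order of $G$ is a
constructible function on the excellent space $X$, so it is bounded.
\end{proof}

We also need a consequence of Serre vanishing for $\pi$:
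\begin{equation}\label{eq:serre}
 \text{if $\fa\subset\cO_X$ is an ideal, then
 $\fa\cdot\pi_*\cO_Y(jL)$ is globally generated for $j\gg0$.}
\end{equation}
To see this, embed $Y$ in a projective space over $X$ using $L$. For
large $j$, the sheaf $\pi_*\cO_Y(jL)$ is generated by the forms of
degree $j$. Now write $\fa\cO_Y$ as a quotient of a finite sum of copies of
$\cO_Y(-j_1L)$. For large $j$ this surjection remains surjective after
twisting by $jL$ and applying $\pi_*$, and
$\pi_*(\fa\cO_Y(jL))=\fa\cdot\pi_*\cO_Y(jL)$.

\subsection{A twisted splitting}
We say that a divisor $\Theta$ on $X$ \emph{dominates $A$} if
$\Theta\ge G$ for an effective $\QQ$-Cartier divisor $G$ with
$\pi^*G\ge A$.

\begin{proposition}\label{prop:splitting}
Let $(X,\Theta)$ be a pair that is $+$-regular at a closed point $x$,
and suppose that $\Theta$ dominates $A$. Then there is an
$\cO_X$-linear map
\[
 \Phi:\cB\bigl(-K_X-\Theta+\tfrac12A\bigr)\longrightarrow\cO_X
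\]
that is surjective at $x$.
\end{proposition}
\begin{proof}
Put $\omega_X=\cO_X(K_X)$, and let $G$ be as in the definition. Since
$\Theta-G$ is effective, $\omega_X\subset\cB(K_X+\Theta-G)$. Since
$\pi^*G\ge A$, multiplication gives a map
\begin{equation}\label{eq:pairing}
 \cB\bigl(-K_X-\Theta+\tfrac12A\bigr)\otimes\omega_X
 \longrightarrow\cB\bigl(-\tfrac12A\bigr).
\end{equation}
Let $Y_x=\pi^{-1}(x)$, and let $Y_0$ be the closed fiber of $Y$. By
excision, cohomology supported at $x$ or on $Y_x$ can be computed over
a chart $U$ with a single point above $x$. Choose a nonzero class
$\xi\in H^n_x(X,\omega_X)$ annihilated by the maximal ideal $\fm_x$.
We will find a local section $b$ of $\cB(-K_X-\Theta+A/2)$ such that
$b\xi$ has nonzero image in $H^n_{Y_0}(Y^+,\cO(-A/2))$.

After shrinking $U$, choose a generator $b_0$ of the
$\cB(0)$-module $\cB(-K_X-\Theta)$. It is also a section of
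$\cB(-K_X-\Theta+A/2)$. By $+$-regularity, $b_0\xi$ is nonzero in
$H^n_x(X,\cB(0))$. This group equals $H^n_{Y_x}(Y^+,\cO)$, since $p$
acts invertibly on the higher direct images of $\cO_{Y^+}$ by (V1).
Hence the image $\zeta_0$ of $b_0\xi$ in $H^n_{Y_x}(Y^+,\cO(-A/2))$ is
nonzero.

By \eqref{eq:serre}, for some $j$ there are global sections
$a_1,\ldots,a_l$ of $\fm_x\cdot\pi_*\cO_Y(jL)$ with no common zero on
$Y^\circ=Y\setminus Y_x$. Choose $q$ so large that the divisors
\[
 M_i=-\tfrac12A+\frac{ij}{q}L,\qquad 0\le i\le l,
\]
are antiample. Let $x_1=p,x_2,\ldots,x_t$ generate $\fm_x$ on $U$. A
power of each $x_i$ annihilates $\zeta_0$. Hence there is a monomial
$b_1$ in the $x_i^{1/q}$ such that $\zeta=b_1\zeta_0$ is nonzero and
is annihilated by every $x_i^{1/q}$. By Lemma~\ref{lem:roots}, each
global root $a_i^{1/q}$ maps $\zeta$ to zero in
$H^n_{Y_x}(Y^+,\cO(M_1))$.

Write $h^s(M)$ for the $s$-th cohomology group of $\cO(M)$ on
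$(Y^\circ)^+$ with supports in $Y_0\setminus Y_x$. Apply (V2) over
$\Lambda$ and over the local ring of $U$ above $x$. The long exact
sequence of supports gives $h^s(M_i)=0$ for $s\le n-2$, and exact
sequences
\begin{equation}\label{eq:supports}
 0\longrightarrow h^{n-1}(M_i)\longrightarrow
 H^n_{Y_x}\bigl(Y^+,\cO(M_i)\bigr)\longrightarrow
 H^n_{Y_0}\bigl(Y^+,\cO(M_i)\bigr).
\end{equation}
On $(Y^\circ)^+$, the Koszul complex of the sections $a_i^{1/q}$,
\[
 0\longrightarrow\cO(M_0)\longrightarrow\cO(M_1)^{\oplus l}
 \longrightarrow\cdots\longrightarrow\cO(M_l)\longrightarrow0,
\]
is exact. Its terms have no cohomology with these supports in degrees
at most $n-2$. Thus $h^{n-1}(M_0)\to h^{n-1}(M_1)^{\oplus l}$ is
injective. If $\zeta$ had zero image in $H^n_{Y_0}(Y^+,\cO(M_0))$, then
\eqref{eq:supports} would place it in the kernel of this injection.
Its image is therefore nonzero, and we take $b=b_1b_0$.

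Let $\cN$ be the direct image of $\cO_{Y^+}(-A/2)$ on $Y$. Grothendieck
duality and local duality identify $\Hom_Y(\cN,\omega_Y)$ with the
Matlis dual of $H^n_{Y_0}(Y,\cN)$. This holds for coherent sheaves, and
passes to $\cN$ by taking colimits. So there is a map
$\Psi:\cN\to\omega_Y$ that does not annihilate the image of $\zeta$.
It follows that $\pi_*\Psi$ sends $b\xi$ to a nonzero element of
$H^n_x(X,\pi_*\omega_Y)$. This group is $H^n_x(X,\omega_X)$, because the
inclusion $\pi_*\omega_Y\subset\omega_X$ is an equality in codimension
one. Composing \eqref{eq:pairing} with $\pi_*\Psi$ defines
\[
 \Phi:\cB\bigl(-K_X-\Theta+\tfrac12A\bigr)\longrightarrow
 \mathcal Hom(\omega_X,\omega_X)=\cO_X,
\]
and $\Phi(b)\xi\ne0$. As $\fm_x\xi=0$, the function $\Phi(b)$ is a unit
at $x$.
\end{proof}

\subsection{Uniform generation}
The sheaves $\cB(M)$ are not coherent, so Serre's theorem does not give
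them global sections. The next lemma replaces it modulo $p$.

\begin{lemma}\label{lem:generation}
There is an integer $j_0$ such that, for every ample $\QQ$-divisor $M$
on $Y$ and every $j\ge j_0$, the multiplication map
\[
 H^0\bigl(Y^+,\cO(M+nL)\bigr)\otimes_\Lambda\pi_*\cO_Y(jL)
 \longrightarrow\cB\bigl(M+(n+j)L\bigr)/p
\]
is surjective.
\end{lemma}
\begin{proof}
Write twists by $L$ as $\cF(j)$. Call a quasi-coherent sheaf $\cF$ on
$Y$ \emph{$m$-acyclic} if $H^i(Y,\cF(j))=0$ for all $i>0$ and $j\ge m$.
Such a sheaf is $(m+n)$-regular. By Castelnuovo--Mumford regularity
\citep[\S8.1]{Quillen}, $\cF(m+n)$ is then globally generated, and its
sections generate those of all higher twists. Choose $m_0\ge0$ such
that $\cO_Y$ is $m_0$-acyclic. The long exact sequence shows that the
kernel of the evaluation map
\[
 \bigoplus_{H^0(Y,\cF(m+n))}\cO_Y(-m-n)\longrightarrow\cF
\]
is $(m+n+m_0)$-acyclic.

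Now let $\cF$ be the direct image of $\cO_{Y^+}(M)/p$ on $Y$. By (V1),
it is $0$-acyclic, and every section of $\cF(n)$ lifts to
$H^0(Y^+,\cO(M+nL))$. Iterating the construction gives an exact sequence
\[
 \cP_n\longrightarrow\cdots\longrightarrow\cP_0\longrightarrow\cF
 \longrightarrow0,
\]
where $\cP_i$ is a direct sum of copies of $\cO_Y(-e_i)$. Here $e_0=n$,
and the $e_i$ do not depend on $M$. Choose $j_0$ so that all the
sheaves $\cO_Y(n+j-e_i)$ have no higher direct images under $\pi$ for
$j\ge j_0$. If $\cK_i$ is the kernel of the map out of $\cP_i$, then
\[
 R^1\pi_*\cK_0(n+j)\subset R^2\pi_*\cK_1(n+j)\subset\cdots\subset
 R^{n+1}\pi_*\cK_n(n+j)=0.
\]
Thus $\pi_*\cP_0(n+j)\to\pi_*\cF(n+j)$ is surjective. Since the sections
of $\cF(n)$ lift, its image lies in the image of the multiplication
map. Finally, $\cB(M+(n+j)L)/p$ is a subsheaf of $\pi_*\cF(n+j)$.
\end{proof}

\section{Subadjunction in the closed fiber}\label{sec:subadjunction}

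We keep $X$, $Y$, $A$ and $L$ as above. The subvariety in the following
theorem need not be a log canonical center of the given pair.

\begin{theorem}\label{thm:subadjunction}
Let $(X,\Theta)$ be a pair such that $\Theta$ dominates $A$. Let
$W\subset X_0$ be a subvariety of positive dimension containing a
closed point at which $(X,\Theta)$ is $+$-regular. Let $\cC$ be a convex
cone of $\RR$-Cartier divisors on $X$, with $0\in\cC$. Suppose that on
every subvariety of $X_0$ strictly containing $W$, some member of $\cC$
is big.

Let $\Wb$ be the normalization of $W$, and let $\tau:W'\to\Wb$ be a
birational morphism from a normal projective variety. Then there are
$E\in\cC$, an ample $\RR$-divisor $P$ on $W'$, and an effective
$\RR$-divisor $\Gamma$ on $\Wb$ such that
\[
 (K_X+\Theta+E)|_{\Wb}\sim_\RR K_{\Wb}+\tau_*P+\Gamma.
\]
\end{theorem}

\subsection{Thin maps}
A section defined on a closed subspace need not extend to $X$. Roots of
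its local lifts still agree closely enough to act on the following
maps. In this subsection, $V$ is a closed subspace of $X$ with
$W\subset V$ and $p\in\cI_V$.

\begin{definition}
An $\cO_X$-linear map $\varphi:\cB(M)\to\cO_W$ is \emph{$(V,q)$-thin}
if $\varphi(y)=0$ for every section $y$ over a chart such that
$y^q\in\cI_V\cB(qM)$.
\end{definition}

\begin{lemma}\label{lem:component}
Suppose that $V=V'\cup T$ is reduced, where $V'$ and $T$ are reduced
closed subspaces and $W\not\subset T$. Then every $(V,q)$-thin map is
$(V',q)$-thin.
\end{lemma}
\begin{proof}
If $y^q\in\cI_{V'}\cB$ and $a\in\cI_T$, then $(ay)^q\in\cI_V\cB$. Hence
$\cI_T$ annihilates $\varphi(y)$. Since $W$ is integral and not
contained in $T$, this forces $\varphi(y)=0$.
\end{proof}

\begin{lemma}\label{lem:cut}
For $1\le i\le l$, let $G_i$ be a Cartier divisor on $X$, let
$s_i\in H^0(V,\cO_V(G_i))$ vanish on $W$, and let $0<\alpha_i\le1$.
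Let $V'\subset V$ be the reduced zero locus of $s_1\cdots s_l$. There is
a power $q_0$ of $p$ with the following property. For every $q\ge q_0$,
every $M$, and every nonzero $(V,q)$-thin map
$\varphi:\cB(M)\to\cO_W$, there are an integer $0\le j<q/\alpha_1$ and
a nonzero $(V',q/q_0)$-thin map
\[
 \cB\Bigl(M-\frac1q\sum_i\lfloor j\alpha_i\rfloor G_i\Bigr)
 \longrightarrow\cO_W.
\]
\end{lemma}
\begin{proof}
On a chart, lift $s_i$ to a section $\tilde s_i$ of $\cO_X(G_i)$, and
choose a $q$-th root $r_i\in\cB(G_i/q)$. For $j\ge0$ define a map on
the sheaf in the statement by
\[
 \varphi_j(y)=\varphi(\rho_jy),\qquad
 \rho_j=\prod_ir_i^{\lfloor j\alpha_i\rfloor}.
\]
Other choices give an element $\rho'_j$ whose $q$-th power agrees with
$\rho_j^q$ modulo $\cI_V\cB$. Since $p\in\cI_V$, it follows that
$(\rho_jy-\rho'_jy)^q\in\cI_V\cB$. By thinness, $\varphi_j$ is
independent of the choices. The local maps therefore glue, and
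$\varphi_j$ is again $(V,q)$-thin.

We have $\varphi_0=\varphi\ne0$. If $j\alpha_1\ge q$, then $\rho_j$ is
divisible by $\tilde s_1\in\cI_W\cO_X(G_1)$, so $\varphi_j=0$. Choose
$j$ with $\varphi_j\ne0$ and $\varphi_{j+1}=0$. Put $r=\prod r_i$ and
$\tilde s=\prod\tilde s_i$. Since all $\alpha_i\le1$, the product
$\rho_jr$ is divisible by $\rho_{j+1}$. Thus $\varphi_j$ annihilates
$r\cB$.

Choose $q_0$ so that $\cI_{V'}^{q_0}$ lies in the ideal of the zero
scheme of $s_1\cdots s_l$ in $V$. This choice involves only $V$ and
the sections. If $y^{q/q_0}\in\cI_{V'}\cB$, then $y^q=c+\tilde sb$ with
$c\in\cI_V\cB$ and $b\in\cB$. The section $y_1=y-rb^{1/q}$ satisfies
$y_1^q\in\cI_V\cB$. Hence
$\varphi_j(y)=\varphi_j(y_1)+\varphi_j(rb^{1/q})=0$.
\end{proof}

\subsection{From thin maps to the canonical class}
We first choose all the sections used for cutting. Only afterwards do
we let $q$ grow.

\begin{proof}[Proof of Theorem~\ref{thm:subadjunction}]
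We construct a finite chain of closed subspaces from $\{p=0\}$ down to
$W$. Each step will be as in Lemma~\ref{lem:component} or
Lemma~\ref{lem:cut}, and in the second case
$\sum\alpha_iG_i\in\cC$.

First cut successively by generators of $\fm$, regarded as sections for
the divisor $G_1=0$. This leads to $X_0$. Suppose that we have reached a
reduced subspace $V\supsetneq W$. If a component of $V$ does not contain
$W$, remove it. Otherwise $V$ has a component $T\supsetneq W$, and some
member of $\cC$ is big on $T$. Bigness is an open condition, so we can
write this member as $\sum\alpha_iG_i$, with $\alpha_i>0$ and with
Cartier divisors $G_i$ that are big on $T$. Let $\cJ\subset\cO_V$ be the
ideal of the union of $W$ and the other components of $V$. It is
identified with a nonzero ideal of $\cO_T$. After replacing each $G_i$
by a large multiple, we have $\alpha_i\le1$, and there are nonzero
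sections $s_i$ of $\cJ\otimes\cO(G_i)$. Their product does not vanish
on $T$, so its zero locus is strictly smaller than $V$. By Noetherian
induction the chain ends at $W$.

Consider the finite-dimensional real vector space spanned by
$K_X+\Theta$ and all the divisors $G_i$ of the chain. Below,
\emph{bounded} means bounded in this space independently of $q$.

Let $q_1$ be the product of the numbers $q_0$ attached to the cuts, and
put $q'=qq_1$. Take $\Phi$ from Proposition~\ref{prop:splitting} at the
given point of $W$. Its composite $\overline\Phi$ with
$\cO_X\to\cO_W$ is nonzero and annihilates $p\cB$. Choose the largest
$j$ for which $y\mapsto\overline\Phi(p^{j/q'}y)$ is nonzero. By
Lemma~\ref{lem:roots}, this map is $(\{p=0\},q')$-thin. Apply
Lemmas~\ref{lem:component} and~\ref{lem:cut} along the chain. We obtain
a nonzero $(W,q)$-thin map
\[
 \varphi:\cB\bigl(\tfrac12A-D_q\bigr)\longrightarrow\cO_W,
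\]
where $D_q$ is a $\QQ$-Cartier divisor on $X$. A cut at level
$q''\ge q$ contributes to $D_q$ the divisor $(j/q'')\sum\alpha_iG_i$,
up to coefficients of size at most $1/q''$. The ratio $j/q''$ is less
than $1/\alpha_1$. Hence there is a bounded $E_q\in\cC$ such that
$qD_q-q(K_X+\Theta+E_q)$ is bounded. Choose a Cartier divisor $N_q$ in
the same space with $N_q-qD_q$ bounded. Then
\begin{equation}\label{eq:error}
 B_q=N_q-(q-1)(K_X+\Theta+E_q)
\end{equation}
is bounded as well.

Write $q=p^e$, and let $F$ be the absolute Frobenius. Taking $q$-th
powers gives an additive surjection
\[
 \cB\bigl(\tfrac12A-D_q\bigr)\longrightarrow
 \cB\bigl(\tfrac q2A-qD_q\bigr)\otimes\cO_W.
\]
Thinness says that $\varphi$ vanishes on its kernel. The rule
$\psi(y^q)=\varphi(y)$ therefore defines a nonzero $\cO_W$-linear map
\[
 \psi:F^e_*\Bigl(\cO_W(-N_q)\otimes
 \cB\bigl(\tfrac q2A+N_q-qD_q\bigr)\Bigr)\longrightarrow\cO_W.
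\]

It remains to restrict $\psi$ to a sheaf of rank one. Choose an
effective Cartier divisor $S'$ on $W'$ such that $S'-\tau^*B_q$ is
ample for all $q$, and put $S=\tau_*S'$. Regard sheaves on $\Wb$ as
sheaves on $W$ by direct image. Since $\cO_{\Wb}(S)$ is a coherent
fractional ideal, there is an ideal $\fa\subset\cO_X$, not contained in
$\cI_W$, with
\begin{equation}\label{eq:conductor}
 \fa\cdot\cO_{\Wb}(S)\subset\cO_W.
\end{equation}
Fix $j$ large enough for Lemma~\ref{lem:generation} and for
\eqref{eq:serre} with this ideal. Now take $q$ so large that
\[
 M=\tfrac q2A+N_q-qD_q-(n+j)L
\]
is ample. By those two results, the global sections of
$\fa\cdot\cB(M+(n+j)L)$ generate $\cB(M+(n+j)L)\otimes\cO_W$ at the
generic point of $W$. For one such section $\sigma$, the map
\[
 \theta:F^e_*\cO_W(-N_q)\longrightarrow\cO_W,\qquad
 \theta(f)=\psi(f\sigma),
\]
is nonzero. Extend $\theta$ linearly to rational sections. On a chart,
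write $\sigma=\sum a_i\sigma_i$ with $a_i\in\fa$. If $f$ is a section of
$\cO_{\Wb}(S-N_q)$, then each $fa_i$ is a section of $\cO_W(-N_q)$ by
\eqref{eq:conductor}. Clearing denominators shows that
$\theta(f)=\sum\psi((fa_i)\sigma_i)$, which is regular. Thus $\theta$
gives a nonzero $\cO_{\Wb}$-linear map
\[
 F^e_*\cO_{\Wb}(S-N_q)\longrightarrow\cO_{\Wb}.
\]
By duality for Frobenius on the smooth locus of $\Wb$, the divisor
$N_q|_{\Wb}-S-(q-1)K_{\Wb}$ is linearly equivalent to an effective
divisor $\Gamma'$. Using \eqref{eq:error}, we get
\[
 (q-1)\bigl((K_X+\Theta+E_q)|_{\Wb}-K_{\Wb}\bigr)\sim_\RR
 \tau_*(S'-\tau^*B_q)+\Gamma'.
\]
Dividing by $q-1$ proves the theorem.
\end{proof}

\section{Rational curves and projectivity}\label{sec:curves}

Theorem~\ref{thm:subadjunction} reduces both main results to
bend-and-break on a variety over $k$. We use repeatedly that the curves
of bounded ample degree on a projective scheme have only finitely many
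numerical classes. We also use the Nakai--Moishezon criterion for real
line bundles on proper algebraic spaces
\citep[Theorems~1.3 and~1.6]{FujinoMiyamoto}, and the fact that
ampleness can be checked on $X_0$ \citep[Tag~0D3A]{Stacks}.

\subsection{The projective case}
The sharp form of bend-and-break is due to \citet[Theorem~1.1]{JLR}.
Let $V$ be a projective $k$-variety of dimension $w$, let $N$ be a nef
$\RR$-Cartier divisor, and let $C$ be a curve in the smooth locus with
$K_V\cdot C<0$. Then $V$ contains a rational curve $R$ with
\begin{equation}\label{eq:break}
 N\cdot R\le(w+1)\frac{N\cdot C}{-K_V\cdot C}.
\end{equation}

\begin{proposition}\label{prop:ray}
Let $(X,\Delta)$, $Z$ and $d$ be as in Theorem~\ref{thm:cone}, and let
$H$ be an ample $\RR$-divisor. Suppose that $D=K_X+\Delta+H$ is nef and
not ample, and that $D|_Z$ is ample. Then there is a rational curve $C$
with $D\cdot C=0$ and $H\cdot C\le d+1$.
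\end{proposition}
\begin{proof}
By Nakai--Moishezon, $D$ is not big on some subvariety $W\subset X_0$
of dimension $w>0$. Choose $W$ maximal. It is not contained in $Z$, so
it has a closed point $x\notin Z$.

Fix $0<\varepsilon<1/4$. Choose an effective ample $\QQ$-divisor $A$
on $X$ that avoids $x$ and such that $\varepsilon H-A$ is ample. Apply
Theorem~\ref{thm:subadjunction} with $Y=X$, $\Theta=\Delta+A$,
$\cC=\RR_{\ge0}D$ and $W'=\Wb$. It gives $c\ge0$ such that
\begin{equation}\label{eq:negative}
 K_{\Wb}\cdot C'\le\bigl((1+c)D-(1-\varepsilon)H\bigr)\cdot C'
\end{equation}
for every general complete intersection curve $C'$ of very ample
divisors on $\Wb$. Such curves lie in the smooth locus.

The numerical dimension $\nu$ of $D|_{\Wb}$ is less than $w$. As
$t\to0$, the number $H\cdot(D+tH)^{w-1}\cdot\Wb$ has order exactly
$t^{w-1-\nu}$, while $D\cdot(D+tH)^{w-1}\cdot\Wb=O(t^{w-\nu})$.
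Approximating $D+tH$ by rational classes, we can make
$(D\cdot C')/(H\cdot C')$ arbitrarily small. Apply \eqref{eq:break} with
$N=H+D/\varepsilon$. By \eqref{eq:negative}, there is a rational curve
$R_\varepsilon\subset\Wb$ with
\[
 \bigl(H+D/\varepsilon\bigr)\cdot R_\varepsilon
 \le\frac{w+1}{1-2\varepsilon}.
\]
These curves have bounded $H$-degree, so one numerical class occurs for
arbitrarily small $\varepsilon$. That class has $D$-degree zero and
$H$-degree at most $w+1$. The image in $X$ of a curve in this class is
the required curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
We use the convexity argument of \citet[Theorem~1.24]{KM}. The rational
curves that satisfy (1) and are negative on $K_X+\Delta+H$ have
$H$-degree less than $d+1$. Let $C_1,\ldots,C_r$ represent their
numerical classes, and let $\Sigma$ be the right side of (2). It is a
closed subcone of $\NE(X)$, and it contains the class of every rational
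curve satisfying (1).

Suppose that $\Sigma\ne\NE(X)$. Choose an $\RR$-Cartier divisor $M$ that
is positive on $\Sigma\setminus\{0\}$ and negative somewhere on
$\NE(X)$. Let $\mu>0$ be the largest number for which $N=H+\mu M$ is
nef. Then $N$ is not ample, and it is positive on
$\Sigma\setminus\{0\}$. In particular $N|_Z$ is ample, by Kleiman's
criterion. A nonzero class in $\NE(X)\cap N^\perp$ lies outside
$\Sigma$, so is negative on $K_X+\Delta$. By compactness,
$H'=tN-(K_X+\Delta)$ is ample for large $t$.
Proposition~\ref{prop:ray}, applied to $H'$, gives a rational curve
$C$ with $N\cdot C=0$ and
\[
 0<-(K_X+\Delta)\cdot C=H'\cdot C\le d+1.
\]
Then $[C]\in\Sigma$, which contradicts the positivity of $N$ on
$\Sigma\setminus\{0\}$.
\end{proof}

\subsection{Curves on a proper algebraic space}
On a nonprojective space, the divisor to which we apply subadjunction
need not be nef. The curves available for bend-and-break may then meet
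the singular locus. We account for this with the Jacobian ideal.

\begin{lemma}\label{lem:uniruled}
Let $\Wb$ be a normal integral proper algebraic space of dimension
$w>0$ over $k$, and let $\tau:W'\to\Wb$ be a birational morphism from a
normal projective variety. Let $D$ be an $\RR$-Cartier divisor with
$D\sim_\RR K_{\Wb}+\tau_*P+\Gamma$, where $P$ is ample and $\Gamma$ is
effective. Suppose that $N$ is nef on $\Wb$ and that $D+N$ is not big.
Then $W'$ contains a rational curve $R$, not contracted by $\tau$, with
\[
 \bigl(\tfrac12P+\tau^*N\bigr)\cdot R\le2w.
\]
\end{lemma}
\begin{proof}
Write $\Omega=\Omega^1_{W'/k}$. Choose a normal projective modification
$\rho:W''\to W'$ that is an isomorphism over the smooth locus and has
the following two properties. The quotient of $\rho^*\Omega$ by its
torsion is a vector bundle $\mathcal Q$, and the $w$-th Fitting ideal of
$\Omega$ generates an invertible ideal $\cO(-J)$. Put
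$K^\sharp=c_1(\mathcal Q)+J$. Its direct image on $\Wb$ is a canonical
divisor. Let $f:C\to W'$ be a map from a smooth projective curve whose
image meets the smooth locus. Then $f$ lifts to $W''$, and the torsion
of $f^*\Omega$ has length $J\cdot C$. Counting this length in the
degree, we have $\deg f^*\Omega=K^\sharp\cdot C$.

We claim that $K^\sharp+\rho^*(P/2+\tau^*N)$ is not pseudoeffective.
Otherwise $K^\sharp+\rho^*(P+\tau^*N)$ would be big. It would be
$\RR$-linearly equivalent to $A''+E''$, with $E''$ effective and $A''$
effective, ample and without $\tau\rho$-exceptional components. Then
$D+N$ would be equivalent to the effective $\RR$-Cartier divisor
$(\tau\rho)_*(A''+E'')+\Gamma$. The pullback of this divisor is at
least $A''$, so $D+N$ would be big. This proves the claim.

Choose a $\QQ$-divisor $N'$ on $W'$ such that $N'-P/2-\tau^*N$ is ample
and $K^\sharp+\rho^*N'$ is still not pseudoeffective. Let $W^\circ$ be
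the smooth open subset of $W'$ on which $\tau$ is a local isomorphism.
The pseudoeffective cone is dual to the cone of movable curves
\citep{BDPP}, also in characteristic $p$
\citep[Theorem~2.22]{FulgerLehmann}. Hence there is a map $f:C\to W'$
as above, with image meeting $W^\circ$, such that
\[
 \kappa=-K^\sharp\cdot C>N'\cdot C>0.
\]
Let $g$ be the genus of $C$, and precompose $f$ with a $k$-linear
Frobenius of degree $q$. The source $C_q$ of the resulting map $f_q$
still has genus $g$. By \citet[Theorem~I.2.16]{Kollar}, the scheme of
maps from $C_q$ to $W'$ has dimension at $f_q$ at least
\[
 \dim\Hom(f_q^*\Omega,\cO)-\dim\Ext^1(f_q^*\Omega,\cO)
 =q\kappa+w(1-g).
\]
So $f_q$ still deforms after we fix the images of
$b=\lfloor q\kappa/w\rfloor-g$ points of $f_q^{-1}(W^\circ)$. By
\citet[Proposition~3.5]{Debarre}, a rational curve $R$ passes through
one of these images and satisfies $N'\cdot R\le2q(N'\cdot C)/b$. For
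large $q$, the right side is less than $2w$. Since $R$ meets $W^\circ$,
it is not contracted by $\tau$.
\end{proof}

\begin{proposition}\label{prop:ample}
Let $(X,\Theta)$ be a pair that is $+$-regular at all closed points,
and suppose that $\Theta$ dominates $A$ as in
Section~\ref{sec:splitting}. Let $N$ be a nef $\RR$-Cartier divisor with
positive degree on every rational curve. Then $K_X+\Theta+mN$ is ample
for $m\gg0$. In particular, $X$ is projective.
\end{proposition}
\begin{proof}
Put $D=K_X+\Theta$. Suppose that on some positive-dimensional subvariety
$W\subset X_0$, none of the divisors $D+mN$ with $m\ge0$ is big. Choose
$W$ maximal, and let $\cC$ be the cone spanned by these divisors.
Theorem~\ref{thm:subadjunction} gives
\[
 (cD+m_0N)|_{\Wb}\sim_\RR K_{\Wb}+\tau_*P+\Gamma
\]
with $c\ge1$ and $m_0\ge0$. Adding $mN$ to the left side never makes it
big. By Lemma~\ref{lem:uniruled}, for each $m$ there is a rational
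curve $R_m\subset W'$, not contracted by $\tau$, with
\[
 \bigl(\tfrac12P+m\tau^*N\bigr)\cdot R_m\le2\dim W.
\]
These curves have finitely many numerical classes, so
$\tau^*N\cdot R_m=0$ for large $m$. The image of such a curve in $X$
contradicts the hypothesis on $N$.

Thus on every positive-dimensional subvariety $V\subset X_0$, some
$D+mN$ is big. It remains big when $m$ increases. On a projective model
of $V$, write it as the sum of an ample and an effective divisor. This
shows that it is also big on every subvariety of $V$ not contained in a
certain proper closed subset. By Noetherian induction, a single $m$
works for all subvarieties of $X_0$. Then $D+mN$ is nef, and has
positive top self-intersection on each of them. It is ample on $X_0$ by
Nakai--Moishezon. Nearby $\QQ$-Cartier divisors on $X$ are ample on
$X_0$, and hence on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
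An ample divisor is positive on curves and nonnegative on $\NE(X)$, so
(1) implies (2). Assume (2), and choose $N$ in the relative interior of
the nef cone. If $N\cdot C=0$ for a curve $C$, then every nef class
vanishes on $C$. Since $\NE(X)$ is dual to the nef cone, this gives
$-[C]\in\NE(X)$. Hence $N$ is positive on every rational curve, which
is (3).

Assume (3), and let $(X,\Delta)$ be stably $+$-regular. Choose $Y$ and
$A$ as in Section~\ref{sec:splitting}, and a nonempty affine open subset
of $X$ disjoint from $\pi(\Supp A)$. Its complement has pure codimension
one, so it is the support of an effective $\QQ$-Cartier divisor $G$.
For a small rational $\varepsilon>0$, the pair $(X,\Delta+\varepsilon G)$
is $+$-regular at all closed points. The support of $\pi^*G$ contains
that of $A$. After we replace $A$ by a small multiple,
$\Delta+\varepsilon G$ dominates $A$. Proposition~\ref{prop:ample} now
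gives (1).

Finally, a Cartier divisor that is positive on every curve satisfies
(3). So $X$ is projective, and the last assertion reduces to Kleiman's
criterion for projective schemes.
\end{proof}

\begin{corollary}\label{cor:integers}
Let $X$ be a regular algebraic space, proper and flat over a nonempty
open subscheme $S$ of $\Spec\ZZ$. Suppose that a line bundle $N$ on $X$
is nef on the geometric fiber over each closed point of $S$, and is
positive on all rational curves in these fibers. Then $X$ is projective
over $S$.
\end{corollary}
\begin{proof}
We may assume that $X$ is connected. Construct $Y$, $A$ and an integral
divisor $G$ over $S$ as in the preceding proof. Choose an integer $l$
larger than the order of $G$ at every point. For a prime $p\in S$, make
the base change to the ring of Witt vectors of $\overline{\mathbb F}_p$.
This preserves regularity of $X$, normality of $Y$ and the orders of
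$G$. Apply Lemma~\ref{lem:regular} and Proposition~\ref{prop:ample} to
each connected component. It follows that $K_X+G/l+mN$ is ample on the
fiber over $p$ for all large $m$. Ampleness is open on $S$, so a value
of $m$ that works for one prime works for all but finitely many.
Increasing $m$ takes care of the others.
\end{proof}

\begin{remark}
If $\Delta$ is $\QQ$-Cartier, it suffices in Theorem~\ref{thm:cone} that
$(X,(1-t)\Delta)$ be $+$-regular outside $Z$ for all small rational
$t>0$. Apply Proposition~\ref{prop:ray} to $(1-t)\Delta$ and
$H+t\Delta$, and let $t\to0$ among finitely many curve classes. Some
hypothesis of splitting type is needed for our proof, since
Proposition~\ref{prop:splitting} must give a map that is nonzero modulo
$\cI_W$. We therefore do not obtain the cone theorem for all klt pairs.
Nor do we construct the contractions of the extremal rays.
\end{remark}

\end{document}
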